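\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\NE}{\mathrm{NE}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\newcommand{\br}[1]{\langle #1 \rangle}
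\newcommand{\step}[1]{\vskip .1in \noindent {\em #1}}

\begin{document}

\title{Lifts of rational curves and quantum periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the regularized quantum period of every Fano manifold has non-negative integer coefficients and satisfies the Dwork congruences, and that the mirror map of every Calabi-Yau complete intersection in a Fano manifold is integral. A curve class contributes to the quantum period exactly when it contains a free rational curve. It follows that Koll\'ar's conjecture on the symplectic invariance of rational connectedness holds for Fano manifolds of any dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The quantum period of a Fano manifold, as studied by Coates, Corti, Galkin, Golyshev, and Kasprzyk \cite{ccggk}, is a generating function for the descendant Gromov-Witten invariants of a point. Mirror symmetry identifies its regularization with the series of constant terms of the powers of a Laurent polynomial. One therefore expects its coefficients, which a priori are rational numbers of either sign, to be non-negative integers. Tonkonog \cite{tonkonog} obtains a Laurent polynomial with the right constant terms from any monotone Lagrangian torus. Mandel \cite{mandel} and Johnston \cite{johnston} obtain integrality from logarithmic Gromov-Witten theory, under hypotheses on an anticanonical divisor. An arbitrary Fano manifold is not known to contain such a torus or such a divisor, and this paper requires neither.

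Let $X$ be a complex Fano manifold of dimension $n$, and $\NE \subset H_2(X,\Z)/\text{torsion}$ the monoid of effective curve classes. Write $|\beta| = c_1(X)\cdot \beta$. For $\beta \ne 0$ let $M_\beta = \Mbar_{0,1}(X,\beta)$, let $\LL$ be the cotangent line at the marking, and let $\psi = c_1(\LL)$. If $\gamma$ is the class of a point ($s=0$) or of a curve ($s=1$), put
\[ \br{\gamma}_\beta = \int_{[M_\beta]^{\vir}} \psi^{|\beta|-2+s} \ev^* \gamma . \]
A negative power of $\psi$ is read as zero. For $\beta = 0$ we set $\br{\pt}_0 = 1$, and $\br{\gamma}_0 = 0$ for curve classes. The {\em regularized quantum period} is $\sum_\beta |\beta|! \br{\pt}_\beta z^\beta$. A non-constant map $f: \PP^1 \to X$ is {\em free} if $f^*TX$ is globally generated. Our first result is:

\begin{theorem} \label{thm:period}
Let $X$ be a Fano manifold and $\beta \neq 0$. Then $|\beta|! \br{\pt}_\beta$ is a non-negative integer. It is non-zero if and only if $\beta$ is the class of a free rational curve.
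\end{theorem}

In particular, the set of free classes of a Fano manifold is a symplectic invariant. Koll\'ar \cite{kollar98} conjectured that rational connectedness of projective manifolds is preserved by symplectic deformation equivalence. Voisin \cite{voisin} proved this for Fano threefolds, and Tian for all threefolds \cite{tian3} and for Fano fourfolds of pseudo-index at least two \cite{tian4}. Combining Theorem \ref{thm:period} with Voisin's use of the rational quotient gives the Fano case in every dimension.

\begin{theorem} \label{thm:kollar}
A smooth projective variety that is symplectic deformation equivalent to a Fano manifold is rationally connected.
\end{theorem}

The finer arithmetic of the period is best stated for complete intersections. Let $L_1,\ldots,L_r$ be nef line bundles with $\sum_i c_1(L_i) = c_1(X)$. Put $J_0 = 1$ and $J_\beta = \ev_* \big( [M_\beta]^{\vir} / \hbar(\hbar - \psi) \big)$, and expand
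\begin{equation} \label{ifun}
\sum_{\beta \in \NE} z^\beta J_\beta \prod_{i=1}^r \prod_{j=1}^{L_i \cdot \beta} (c_1(L_i) + j \hbar) = F(z) + \hbar^{-1} G(z) + O(\hbar^{-2}).
\end{equation}
The series $F = \sum F_\beta z^\beta$ is scalar, and is the regularized quantum period when $r = 1$. The series $G$ takes values in $H^2(X,\Q)$, and $G_\gamma$ denotes its pairing with a curve class $\gamma$. The {\em mirror map} is the substitution
\[ z^\gamma \mapsto z^\gamma \exp( G_\gamma / F ). \]
When the $L_i$ are globally generated, this substitution relates \eqref{ifun} to the Gromov-Witten invariants of the Calabi-Yau manifold cut out by general sections of the $L_i$; see Coates-Givental \cite{cg}. Let $F_{<N}$ be the sum of the terms of $F$ with $L_i \cdot \beta < N$ for all $i$, and let $F(z^p) = \sum F_\beta z^{p\beta}$.

\begin{theorem} \label{thm:mirror}
For any Fano manifold $X$ and any $L_1,\ldots,L_r$ as above:
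\begin{enumerate}
\item The series $F$ has non-negative integer coefficients.
\item {\rm (Dwork congruences)} If $p$ is prime, $t \ge 1$, and $p^t$ divides $N > 0$, then
\[ \frac{F(z)}{F(z^p)} \equiv \frac{F_{<N}(z)}{F_{<N/p}(z^p)} \mod p^t . \]
\item {\rm (Integrality of the mirror map)} For the class $\gamma$ of any curve in $X$, the series $\exp(G_\gamma/F)$ has integer coefficients.
\end{enumerate}
\end{theorem}

Integrality of mirror maps is a long-standing expectation. It was proved for hypergeometric families by Lian-Yau \cite{ly}, Krattenthaler-Rivoal \cite{kr}, and Delaygue \cite{delaygue}, building on Dwork \cite{dwork}. For Greene-Plesser mirrors, Ganatra-Hanlon-Hicks-Pomerleano-Sheridan \cite{ghhps} deduced it from homological mirror symmetry. Kontsevich-Schwarz-Vologodsky \cite{ksv} give a $p$-adic approach at primes of good reduction. Mellit-Vlasenko \cite{mv} proved Dwork congruences for constant terms of Laurent polynomials whose Newton polytope has a single interior lattice point. All of these arguments use a mirror family. Theorem \ref{thm:mirror} applies at every prime, whether or not a mirror is known.

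Our use of lifts parallels the lifting argument of Blakey-Chanda-Sun-Woodward \cite[Section 2.2]{bcsw}. They lift disks in a Fano base to the symplectization of a circle bundle, and show that the lifts are classified by their zeros and poles, whose total order is fixed by the area. Unwanted configurations are then excluded by comparing this total with the least amount that each piece must carry. Lemma \ref{lem:lifts} restates this classification with spheres in place of disks, and our degree counts resemble this comparison. The lifts of all spheres through a general point form an affine cone, whose multiplicity is $\br{\pt}_\beta$. The lifts of a single sphere form an affine space, and the quotient of the two rotation characters is a polynomial whose value at $1$ is $|\beta|! \br{\pt}_\beta$.

Several other ingredients are borrowed. Graph spaces are due to Givental \cite{givental}, and for flag manifolds the interpretation of $J_\beta$ as an equivariant volume is due to Braverman \cite{braverman}. The description of symmetric stable maps is that of Givental-Tonita \cite{gt}. Quantum $K$-theory was used as a source of integrality statements by Jockers-Mayr \cite{jm}, and the passage from values at roots of unity to congruences appears, for example, in Gorodetsky \cite{gorodetsky}. We do not construct a Laurent mirror, and we do not prove Koll\'ar's conjecture for rationally connected varieties that are not deformation equivalent to Fano manifolds.

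\section{Lifting curves to the cone}

In this section, we identify $\br{\pt}_\beta$ with the multiplicity of a space of lifts and deduce Theorem \ref{thm:kollar}. Throughout, $\PP^1 = \C \cup \{\infty\}$ has coordinate $w$, the group $T = \C^\times$ acts by rescaling $w$, and
\[ (q)_k = (1-q)(1-q^2) \cdots (1-q^k). \]

\subsection{Classification of lifts}

The following is the analog for spheres of the classification in \cite{bcsw}.

\begin{lemma} \label{lem:lifts}
Let $f: \PP^1 \to X$ be a morphism and $L$ a line bundle with $k = \deg f^*L \ge 0$. The lifts of $f$ to the total space of $L$ with a given non-zero value at $\infty$ are classified by their zeros, and form the affine space of monic polynomials of degree $k$. The coordinate ring of this space, graded by rescaling the zeros, has Hilbert series $1/(q)_k$.
\end{lemma}

\begin{proof}
A lift is a section of $f^*L \cong \cO(k)$, and the condition at $\infty$ fixes its leading coefficient. The remaining coefficients have weights $1,\ldots,k$.
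\end{proof}

Embed $X \subset \PP^D$ using a very ample line bundle $A$. Choose a very general point $x \in X$. Every rational curve through $x$ is then free \cite[II.3.11]{kollar96}. Since free curves of a given class cover an open subset of $X$, every free class is represented by a curve through $x$. Take coordinates in which $x = [1:0:\ldots:0]$.

Fix $\beta \ne 0$ and put $k = |\beta|$ and $d = A \cdot \beta$. Let $H_\beta$ be the scheme of morphisms $f:\PP^1 \to X$ of class $\beta$ with $f(\infty) = x$. Freeness gives $H^1(f^*TX(-\infty)) = 0$, so $H_\beta$ is empty or smooth of dimension $k$. Let $V$ be the affine space of tuples of polynomials
\[ (P_0,\ldots,P_D), \qquad P_0 \text{ monic of degree } d, \quad \deg P_i < d \ \text{ for } i > 0 . \]
The action $(\tau \cdot P)(w) = \tau^d P(w/\tau)$ of $T$ on $V$ has positive weights, with origin $o = (w^d,0,\ldots,0)$. Each $f \in H_\beta$ has a unique lift $\hat f \in V$ whose entries have no common zero. Thus $\hat f$ is a once-punctured sphere in the affine cone over $X$ minus its vertex, which is the symplectization of a circle bundle over $X$. The map $f \mapsto \hat f$ is a locally closed embedding.

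\begin{definition}
The {\em cone of lifts} $Q_\beta \subset V$ is the closure of $H_\beta$. Its {\em multiplicity} is
\[ \mult(Q_\beta) = \lim_{q \to 1} \, (1-q)^k \sum_{j \ge 0} q^j \dim \C[Q_\beta]_j . \]
\end{definition}

The multiplicity is positive if $H_\beta$ is non-empty, and zero otherwise. Let $\hbar$ be the weight of $T$ on the tangent line to $\PP^1$ at $0$. In the equivariant Chow group of $V$ with $\hbar$ inverted, one has by Brion \cite[Section 4]{brion}
\begin{equation} \label{eqmult}
[Q_\beta] = \mult(Q_\beta) \, \hbar^{-k} \, [o].
\end{equation}

\begin{example} \label{ex:pn}
For $X = \PP^n$ and $A = \cO(1)$ the cone of lifts is all of $V$. The weights $1,\ldots,d$ each occur $n+1$ times, so the multiplicity is $(d!)^{-(n+1)}$.
\end{example}

\subsection{The multiplicity formula}

The space of stable maps through $x$ may have components of excess dimension. The point of the next proof is that all of them become small after lifting.

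\begin{theorem} \label{thm:mult}
For any Fano manifold and any $\beta \ne 0$, we have $\br{\pt}_\beta = \mult(Q_\beta)$.
\end{theorem}

\begin{proof}
A genus zero stable map to $X \times \PP^1$ of class $(\beta,1)$ consists of a main component $f: \PP^1 \to X$ and bubble trees of classes $\beta_a$ attached at distinct points $w_a$. Let $\Gamma$ be the stack of such maps with no bubble at $\infty$ and with $f(\infty) = x$. It carries a $T$-equivariant virtual class of dimension $k$, obtained by Gysin pull-back along the inclusion of $x$. The contraction of Givental \cite{givental} and Lian-Liu-Yau \cite[Lemma 2.6]{lly} restricts to a proper equivariant morphism
\[ \pi: \Gamma \to V, \qquad \pi(f, \{\beta_a, w_a\}) = \hat f \cdot \prod_a (w - w_a)^{A \cdot \beta_a}. \]

\step{Step 1: The maps with at least one bubble have image of dimension less than $k$.}
Let $Y \subset X$ be the union of the rational curves of anticanonical degree one. It is closed, and $x \notin Y$ because free curves have degree at least two. Fix the classes $\beta_a$ and the class $\beta_0$ of $f$; there are finitely many choices. Since $f$ passes through $x$, it varies in a family of dimension $|\beta_0|$. If $|\beta_a| = 1$, then $w_a$ lies in the finite set $f^{-1}(Y)$. Each remaining point $w_a$ contributes at most one parameter. The image therefore has dimension at most
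\[ |\beta_0| + \#\{a : |\beta_a| \ge 2\} < |\beta_0| + \sum_a |\beta_a| = k. \]

\step{Step 2: The virtual class pushes forward to $[Q_\beta]$.}
By Step 1, the image of $\pi$ has dimension at most $k$, and its components of dimension $k$ are those of $Q_\beta$. So $\pi_*[\Gamma]^{\vir}$ is a linear combination of these components. Over the tuples with no common zero, $\Gamma$ is the smooth unobstructed scheme $H_\beta$ and $\pi$ is an embedding. Hence every coefficient is one.

\step{Step 3: Localization.}
At a $T$-fixed point of $\Gamma$ the main component is constant, and there is a single tree, attached at $0$. The fixed locus is thus the fiber of $\ev: M_\beta \to X$ over $x$. Its virtual normal bundle has Euler class $\hbar(\hbar - \psi)$, the two factors coming from moving and from smoothing the node \cite{givental}. Virtual localization \cite{gp} gives
\[ \pi_*[\Gamma]^{\vir} = \left( \int_{[M_\beta]^{\vir}} \frac{\ev^* \pt}{\hbar(\hbar - \psi)} \right) [o] = \br{\pt}_\beta \, \hbar^{-k} \, [o]. \]
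Comparison with Step 2 and \eqref{eqmult} completes the proof.
\end{proof}

\subsection{Rational connectedness}

\begin{proof}[Proof of Theorem \ref{thm:kollar}]
Let $X$ be Fano. Since $H^2(X,\cO_X) = 0$, the cone theorem implies that rational curves span $H_2(X,\Q)$. The variety $X$ is rationally connected, so every point lies on a very free curve \cite[V.2.13, IV.3.9]{kollar96}. Given a rational curve $C$, attach many very free curves to it, each passing through a very general point. Some subcomb with at least one tooth is smoothable \cite[II.7.9]{kollar96}. A general smoothing is free, since it passes through a very general point. Thus $[C]$ is an integer combination of free classes. By Theorem \ref{thm:mult}, the classes $\beta$ with $\br{\pt}_\beta \neq 0$ span $H_2(X,\Q)$.

Let $X'$ be projective and symplectic deformation equivalent to $X$. Genus zero Gromov-Witten invariants are preserved by this equivalence \cite{siebert}, and they determine the descendant invariants \cite{km}. So the classes with $\br{\pt}_\beta \ne 0$ also span $H_2(X',\Q)$.

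Consider the maximal rationally connected fibration of $X'$. This is a proper morphism $\phi: U \to B$ from a dense open subset of $X'$, and any rational curve meeting a very general fiber lies in that fiber \cite[IV.5]{kollar96}. Suppose $\dim B > 0$. Let $Z \subset X'$ be the closure of the preimage of a non-empty divisor in $B$. Its class is non-zero because $X'$ is projective, and $Z$ is disjoint from a general fiber. If $\br{\pt}_\beta \ne 0$, some genus zero stable map of class $\beta$ passes through a very general point. Its image lies in a very general fiber, so $Z \cdot \beta = 0$. This contradicts the spanning property. Hence $B$ is a point.
\end{proof}

\section{Characters at roots of unity}

In this section, we pass from multiplicities to rotation characters and compute their leading terms at each root of unity. For the mirror map the base point must move along a curve, which cannot avoid the locus swept out by non-free curves. We therefore work with virtual structure sheaves \cite{lee}.

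\subsection{The character}

\begin{definition}
For a coherent sheaf $E$ on $X$, let $\chi_0(E) = \chi(X,E)$, and for $\beta \neq 0$ let
\[ \chi_\beta(E) = \frac{1}{1-q} \sum_{j \ge 0} q^j \, \chi\big(M_\beta, \cO^{\vir} \otimes \ev^*E \otimes \LL^{j}\big) \in \Z[[q]] . \]
Pull-backs and tensor products are taken in $K$-theory.
\end{definition}

These are the components of the $K$-theoretic $J$-function of Givental-Lee \cite{gl}. For $X = \PP^n$ they show that $\chi_d(\cO_x) = (q)_d^{-(n+1)}$, which is the Hilbert series of the cone in Example \ref{ex:pn}.

We use the virtual Kawasaki-Riemann-Roch formula of Tonita \cite{tonita}. The inertia stack $IM_\beta$ parametrizes pairs $(u,g)$, where $u$ is a stable map and $g$ is an automorphism of $u$. On $IM_\beta$ the virtual tangent bundle splits into its $g$-fixed part $T^{\rm fix}$ and its moving part $\mathcal N$. For a bundle $W$ with eigenbundles $W_\lambda$, put $\tr W = \sum \lambda W_\lambda$. Then
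\begin{equation} \label{kawasaki}
\chi(M_\beta, \cO^{\vir} \otimes W) = \int_{[IM_\beta]^{\vir}} \frac{\ch(\tr W) \, \td(T^{\rm fix})}{\ch(\tr \Lambda_{-1} \mathcal N^\vee)} .
\end{equation}
On a component where $g$ acts on $\LL$ by $\lambda$, the series $\sum q^j \LL^j$ contributes $(1 - q \lambda e^{\psi})^{-1}$. Hence $\chi_\beta(E)$ is a rational function of $q$ whose finite poles are roots of unity.

Fix a root of unity $\zeta$ of order $m$, and write $q = \zeta e^{-h}$. Apart from the prefactor $1/(1-q)$, a pole at $\zeta$ can arise only from components with $\lambda = \zeta^{-1}$. On such a component,
\begin{equation} \label{psiexp}
\frac{1}{1 - q\lambda e^\psi} = \sum_{j \ge 0} \psi^j \, h^{-j-1} (1 + O(h)).
\end{equation}

\subsection{Symmetric stable maps}

We recall the description of these components from \cite[Sections 7 and 8]{gt}. Suppose $g$ acts on $\LL$ by $\zeta^{-1}$. Then $g$ acts with order $m$ on the component of the domain containing the marking. A node is {\em balanced} if its stabilizer in the group generated by $g$ acts trivially on the tensor product of the tangent lines to the two branches. Cut the domain at the unbalanced nodes, and call the connected piece containing the marking the {\em stem}. The automorphism $g^m$ is the identity on the stem.

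For $m \ge 2$, the $g$-invariant components of the stem form a chain. It runs from the marking to a second fixed point, the {\em end}, and $g$ acts by $\zeta$ on the cotangent line at the end. The rest of the domain consists of $\ell \ge 0$ orbits of $m$ trees each, called {\em legs}, and possibly one tree attached at the end, called the {\em tail}. For $m = 1$ there are only the stem and the legs.

Let $\beta'$ be the class of the quotient of the stem by $g$. Let $\beta_a$ be the class of one leg in the $a$-th orbit, and $\beta''$ the class of the tail, with $\beta'' = 0$ if there is none. These data are locally constant on $IM_\beta$, and the following hold.

\begin{enumerate}
\item[(S1)] We have $\beta = m(\beta' + \beta_1 + \ldots + \beta_\ell) + \beta''$. The quotient of the stem is a stable map, once the marking, the end, and the attaching points of the legs are marked. In particular $\beta' \ne 0$ or $\ell > 0$.
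\item[(S2)] Up to a finite covering, the locus with given data is a fiber product, over copies of $X$, of the stack $S$ of stems with open and closed substacks of the $IM_{\beta_a}$ and $IM_{\beta''}$. Its virtual class is the Gysin pull-back of the product of the virtual classes. The virtual dimension of $S$ is $n + |\beta'| + \ell - 1$ if $m \ge 2$, and one less if $m = 1$.
\item[(S3)] Suppose $m \ge 2$ and $\ell = 0$. The locus is $S$ if $\beta'' = 0$. Otherwise it is $S \times_X I'$, where $I' \subset IM_{\beta''}$ is the locus on which the eigenvalue on $\LL$ differs from $\zeta^{-1}$. The quotient map $\rho: S \to \Mbar_{0,2}(X,\beta')$ satisfies
\[ \rho_*[S]^{\vir} = \tfrac{1}{m} [\Mbar_{0,2}(X,\beta')]^{\vir}, \qquad \psi = \tfrac1m \rho^* \psi_1 . \]
\end{enumerate}

The Fano condition enters through a lower bound on the degree of a leg.

\begin{lemma} \label{lem:legs}
If a one-pointed stable map to $X$ of genus zero has a non-trivial automorphism, then its anticanonical degree is at least two. In particular $|\beta_a| \ge 2$ for every leg.
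\end{lemma}

\begin{proof}
A constant one-pointed map is unstable. A stable one-pointed map of degree one has irreducible domain and is birational onto its image, so it has no non-trivial automorphism. The node at which a leg is attached is unbalanced, so $g^m$ acts non-trivially on that leg.
\end{proof}

\subsection{Leading terms}

Let $L_1,\ldots,L_r$ be as in the introduction. Define
\[ \nu(\beta) = \sum_{i=1}^r \left\lfloor \frac{L_i \cdot \beta}{m} \right\rfloor, \]
and call $\beta \in \NE$ {\em short} if $\nu(\beta) = 0$. For $m = 1$, only the zero class is short.

\begin{proposition} \label{prop:leading}
Let $E$ be the structure sheaf of a point {\rm (}$s=0${\rm )} or of an irreducible curve {\rm (}$s=1${\rm )}, with class $\gamma$. If $\beta$ is short, then $\chi_\beta(E)$ is regular at $\zeta$. For every $\beta$, with $\nu = \nu(\beta)$,
\begin{equation} \label{leading}
\chi_\beta(E) = \frac{1}{m^{\nu} (mh)^{\nu + s}} \sum_{\substack{\beta = m\beta' + \beta'' \\ \beta'' \ {\rm short}}} \br{\gamma}_{\beta'} \, \chi_{\beta''}(\cO_x)\big|_{q = \zeta} + O(h^{1 - \nu - s}).
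\end{equation}
\end{proposition}

\begin{proof}
The case $\beta = 0$ is immediate, so assume $\beta \ne 0$. For a component with eigenvalue $\zeta^{-1}$, property (S1) gives
\begin{equation} \label{budget}
\nu = |\beta'| + \sum_a |\beta_a| + \nu(\beta'') \ge |\beta'| + 2\ell + \nu(\beta'').
\end{equation}
The right side is positive, so no such component exists if $\beta$ is short. A non-zero short class has $m \ge 2$, and hence $\chi_\beta(E)$ is regular at $\zeta$. Formula \eqref{leading} then holds by our conventions for $\br{\gamma}_0$.

Now assume $\nu \ge 1$. Components with other eigenvalues contribute $O(1)$ if $m \ge 2$. If $m = 1$ they contribute $O(h^{-1})$, and by Lemma \ref{lem:legs} they exist only when $\nu = |\beta| \ge 2$. In both cases they belong to the error term.

\step{Step 1: Legs and long tails belong to the error term.}
The class $\psi^j \ev^* \ch(E)$ is pulled back from $S$, and has codimension at least $j + n - s$. By (S2), its product with the virtual class vanishes unless $j \le |\beta'| + \ell - 1 + s$. For $m = 1$ the bound is smaller by one, which offsets the pole of $1/(1-q)$. By \eqref{psiexp} and \eqref{budget}, the contribution of the component has a pole of order at most
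\[ |\beta'| + \ell + s \le \nu + s - \ell - \nu(\beta''). \]
So we need only consider components with $\ell = 0$ and $\beta''$ short. For these $|\beta'| = \nu$, and only the top power of $\psi$ matters. If $m = 1$ then $g$ is the identity, and the contribution is $\br{\gamma}_\beta h^{-\nu-s}$, as claimed. Assume from now on that $m \ge 2$.

\step{Step 2: The contribution of the stem.}
The top power is $j = \nu - 1 + s$, and $\psi^j \ev^*\gamma \cap [S]^{\vir}$ is a zero-cycle. By (S3) and the string equation, its degree is
\[ m^{-j-1} \int_{[\Mbar_{0,2}(X,\beta')]^{\vir}} \psi_1^{j} \ev_1^* \gamma = m^{-\nu-s} \br{\gamma}_{\beta'}. \]
Together with the factor $h^{-j-1}$ from \eqref{psiexp}, this gives $(mh)^{-\nu-s}\br{\gamma}_{\beta'}$.

Every other class in \eqref{kawasaki} that is pulled back from $S$ may now be replaced by its part of degree zero. Consider the virtual tangent space of the stem, with its end marked, as a representation of $\Z/m$. For a smooth stem $u(w) = u'(w^m)$, the index of $u^*TX$ consists of $n$ trivial representations and $\nu$ regular representations. The domain contributes only a trivial representation, with negative sign. The same count holds for a nodal stem, because its nodes can be smoothed equivariantly together with the bundle $u^*TX$, which is pulled back from the quotient. So each non-trivial eigenvalue occurs $\nu$ times, and the denominator in \eqref{kawasaki} supplies the factor
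\[ \prod_{i=1}^{m-1} (1 - \zeta^i)^{-\nu} = m^{-\nu}. \]

\step{Step 3: The contribution of the tail.}
It remains to check that the other factors, including the prefactor $1/(1-\zeta)$, multiply to $\chi_{\beta''}(\cO_x)|_{q = \zeta}$.

If $\beta'' = 0$, the end is not a special point of the domain. Its tangent line must then be subtracted from the virtual tangent space used in Step 2. This multiplies the integrand by $1 - \zeta$, and the product is $1 = \chi_0(\cO_x)$.

If $\beta'' \ne 0$, then $I' = IM_{\beta''}$ because $\beta''$ is short. Over a point of $S$, the fiber product in (S3) cuts the virtual class of $IM_{\beta''}$ by $\ev^* \pt = \ev^* \ch(\cO_x)$. The virtual tangent bundle acquires that of $M_{\beta''}$, minus a trivial bundle on which $g$ acts trivially, plus the line that smooths the node. The dual of this line has trace $\zeta \cdot \tr \LL$, where $\LL$ is now the cotangent line of the tail. The remaining integral is therefore the right side of \eqref{kawasaki} for
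\[ \chi\big(M_{\beta''}, \cO^{\vir} \otimes \ev^* \cO_x \otimes (1 - q \LL)^{-1}\big) \big|_{q = \zeta}. \]
Multiplying by $1/(1-\zeta)$ gives $\chi_{\beta''}(\cO_x)|_{q = \zeta}$.
\end{proof}

\section{Integrality}

In this section, we divide by the character of the lifts of a single curve and prove Theorems \ref{thm:period} and \ref{thm:mirror}.

\subsection{The $q$-period}

Write $k_i = L_i \cdot \beta$ and $\mathsf H_k = 1 + \frac12 + \ldots + \frac1k$. Expanding \eqref{ifun} gives
\begin{equation} \label{FG}
F_\beta = \br{\pt}_\beta \prod_i k_i! , \qquad
G_\gamma = \sum_\beta z^\beta \Big( \br{\gamma}_\beta + \br{\pt}_\beta \sum_i (L_i \cdot \gamma) \mathsf H_{k_i} \Big) \prod_i k_i! .
\end{equation}
By Lemma \ref{lem:lifts}, the lifts of a curve of class $\beta$ to $L_1 \oplus \ldots \oplus L_r$ have character $1/\Pi_\beta$, where $\Pi_\beta = \prod_i (q)_{k_i}$.

\begin{definition}
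Let $C \subset X$ be an irreducible curve of class $\gamma$. Define elements of $\Z[[q]]$ by
\[ a_\beta = \Pi_\beta \, \chi_\beta(\cO_x), \qquad
b_\beta = \Pi_\beta \, \chi_\beta(\cO_C) + a_\beta \sum_{i=1}^r (L_i \cdot \gamma) \sum_{j=1}^{k_i} \frac{q^j}{1-q^j}. \]
Put $a(q,z) = \sum a_\beta z^\beta$ and $b(q,z) = \sum b_\beta z^\beta$. We call $a$ the {\em $q$-period}.
\end{definition}

\begin{theorem} \label{thm:factor}
Each $a_\beta$ lies in $\Z[q]$. Each $b_\beta$ is a rational function whose finite poles are simple and lie at roots of unity. Let $\zeta$ have order $m$, and put $R_\zeta(z) = \sum_{\beta \ {\rm short}} a_\beta(\zeta) z^\beta$. Then, coefficient by coefficient in $z$,
\[ a(\zeta,z) = F(z^m) R_\zeta(z), \qquad b(\zeta e^{-h},z) = \frac{G_\gamma(z^m) R_\zeta(z)}{mh} + O(1). \]
\end{theorem}

\begin{proof}
Write $k_i = m k_i' + k_i''$ with $0 \le k_i'' < m$, so that $\nu(\beta) = \sum k_i'$. At $q = \zeta e^{-h}$, the factor $1 - q^{mj}$ has leading term $jmh$. Each block of $m-1$ factors between consecutive multiples of $m$ has product $m$ at $q = \zeta$. Hence
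\begin{gather*}
\Pi_\beta = m^{\nu}(mh)^{\nu} \prod_i \big( k_i'! \, (\zeta)_{k_i''} \big) \cdot (1 + O(h)), \\
\sum_{j=1}^{k_i} \frac{q^j}{1-q^j} = \frac{\mathsf H_{k_i'}}{mh} + O(1).
\end{gather*}
In every decomposition $\beta = m\beta' + \beta''$ with $\beta''$ short, we have $L_i \cdot \beta' = k_i'$ and $L_i \cdot \beta'' = k_i''$. In particular $\prod_i (\zeta)_{k_i''} = \Pi_{\beta''}(\zeta)$. Multiplying by \eqref{leading} and comparing with \eqref{FG} gives both formulas. It also shows that $a_\beta$ is regular at $\zeta$ and that $b_\beta$ has at most a simple pole there. So $a_\beta$ is a rational function without finite poles and with integer Taylor coefficients, that is, an element of $\Z[q]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period} and Theorem \ref{thm:mirror}(1)]
Taking $\zeta = 1$ gives $F_\beta = a_\beta(1) \in \Z$. The statements about sign and non-vanishing follow from \eqref{FG} and Theorem \ref{thm:mult}. Theorem \ref{thm:period} is the case $r = 1$.
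\end{proof}

\subsection{Congruences}

\begin{proof}[Proof of Theorem \ref{thm:mirror}(2)]
Let $a_{<N}$ denote the truncation of $a$, defined in the same way as $F_{<N}$. Suppose the order $m$ of $\zeta$ divides $N$ and $\beta''$ is short. Then $L_i \cdot (m\beta' + \beta'') < N$ if and only if $L_i \cdot \beta' < N/m$. So Theorem \ref{thm:factor} gives
\[ a_{<N}(\zeta,z) = F_{<N/m}(z^m) R_\zeta(z). \]
Now take $m = p^j$ with $1 \le j \le t$. Since $\zeta^p$ has order $m/p$, we also have
\[ a(\zeta^p,z^p) = F(z^m) R_{\zeta^p}(z^p), \qquad a_{<N/p}(\zeta^p,z^p) = F_{<N/m}(z^m) R_{\zeta^p}(z^p). \]
It follows that the series
\[ \Delta(q,z) = a(q,z) \, a_{<N/p}(q^p,z^p) - a(q^p,z^p) \, a_{<N}(q,z) \]
vanishes at every $p^t$-th root of unity other than $1$. Its coefficients are therefore divisible in $\Z[q]$ by $1 + q + \ldots + q^{p^t - 1}$. Setting $q = 1$ gives $\Delta(1,z) \equiv 0 \bmod p^t$. The denominators in the statement have integer coefficients and constant term one, so the claim follows.
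\end{proof}

\subsection{Mirror maps}

Let $\mu$ be the M\"obius function. The following elementary lemma converts values at roots of unity into an infinite product.

\begin{lemma} \label{lem:sieve}
Let $g = \sum_{\beta \neq 0} g_\beta z^\beta$, with $g_\beta = 0$ for $\beta \notin \NE$. Suppose that for each non-zero $\beta \in \NE$ there are a polynomial $P \in \Z[q]$ and a positive multiple $d$ of the divisibility of $\beta$ such that
\[ P(\zeta) = (d/m) \, g_{\beta/m} \quad \text{whenever $\zeta$ has order $m$ dividing $d$.} \]
Then $\exp(g)$ has integer coefficients.
\end{lemma}

\begin{proof}
The primitive $m$-th roots of unity sum to $\mu(m)$. Hence
\[ n_\beta := \sum_{m \mid d} \frac{\mu(m)}{m} g_{\beta/m} = \frac1d \sum_{\zeta^d = 1} \zeta^{-1} P(\zeta). \]
The right side is the sum of the coefficients of $q^j$ in $P$ over $j \equiv 1 \bmod d$, so $n_\beta \in \Z$. M\"obius inversion gives $g_\beta = \sum_m n_{\beta/m}/m$. Therefore $\exp(g) = \prod_\beta (1 - z^\beta)^{-n_\beta}$.
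\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}(3)]
Since $G_\gamma$ is linear in $\gamma$, we may assume that $\gamma$ is the class of an irreducible curve. Write
\[ G_\gamma/F = \sum g_\beta z^\beta, \qquad b/a = \sum c_\beta(q) z^\beta . \]
Because $a_0 = 1$, each $c_\beta$ is a finite $\Z[q]$-linear combination of coefficients of $b$. So $c_\beta \in \Z[[q]]$ is a rational function whose finite poles are simple and lie at roots of unity. The factor $R_\zeta$ in Theorem \ref{thm:factor} has constant term one and cancels from the quotient, leaving
\[ c_\beta(\zeta e^{-h}) = \frac{g_{\beta/m}}{mh} + O(1). \]
Let $d$ be the divisibility of $\beta \neq 0$. If $m$ does not divide $d$, then $g_{\beta/m} = 0$ and there is no pole at $\zeta$. Thus $P = (1-q^d) c_\beta$ lies in $\Z[q]$. If $m$ divides $d$, then $1 - q^d$ has leading term $dh$, so $P(\zeta) = (d/m) g_{\beta/m}$. Lemma \ref{lem:sieve} now applies.
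\end{proof}

\begin{example}
For the quintic threefold in $\PP^4$, the $q$-period has coefficients $a_d = (q)_{5d}/(q)_d^5$. The first formula of Theorem \ref{thm:factor} is the $q$-analog of Lucas' theorem for these multinomial coefficients. Here $G_\gamma/F = 770 z + 717825 z^2 + \ldots$, and the product in Lemma \ref{lem:sieve} begins
\[ (1-z)^{-770} (1-z^2)^{-717440} \cdots = 1 + 770 z + 1014275 z^2 + \ldots . \]
\end{example}

The same method treats the total space of the canonical bundle. Take $r = 1$. Up to the substitution $z^\beta \mapsto (-1)^{|\beta|} z^\beta$, the mirror map of $K_X$ multiplies $z^\gamma$ by the $|\gamma|$-th power of the series in the next statement.

\begin{corollary}
For any Fano manifold, the series $\exp\big( \sum_{\beta \ne 0} (|\beta|-1)! \br{\pt}_\beta z^\beta \big)$ has integer coefficients.
\end{corollary}

\begin{proof}
Let $\zeta$ have order $m$ dividing $d = |\beta|$. In a decomposition $\beta = m\beta' + \beta''$ with $\beta''$ short, the degree $|\beta''|$ is divisible by $m$ and less than $m$. So $\beta'' = 0$, and $a_\beta(\zeta) = F_{\beta/m}$. Apply Lemma \ref{lem:sieve} with $g_\beta = F_\beta/|\beta|$ and $P = a_\beta$.
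\end{proof}

\end{document}
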